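# Muskat bubbles with Reifenberg-flat initial data: well-posedness, sharp decay and the stability threshold

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the Muskat problem with gravity and surface tension for a bubble in $\mathbb R^d$, for every $d\ge2$, every viscosity contrast and every Bond number $b$. We prove existence, uniqueness and instant analyticity for Reifenberg-flat initial interfaces. These need not be Lipschitz, star-shaped or rectifiable. Flat bubbles within distance $\exp(-C(1+\sqrt{|b|}))$ of a ball evolve globally and converge to a translating ball at an explicit optimal rate. The order $\sqrt{|b|}$ in this threshold is sharp whenever the outer fluid is viscous.

## 1. Introduction

### 1.1 The problem

Let $d\ge 2$ and $n=d-1$, and let $S$ be the unit sphere. A *bubble* is a nonempty bounded open set $\Omega=\Omega^-\subset\mathbb R^d$ with connected boundary $\Gamma$. Put $\Omega^+=\mathbb R^d\setminus\overline\Omega$. In dimensionless form the Muskat problem is

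$$
\begin{gathered}
\Delta\phi_\pm=0\ \text{ in }\Omega_t^\pm,\qquad \nabla\phi_\pm\in L^2(\Omega_t^\pm),\\
\partial_\nu\phi_+=\partial_\nu\phi_-=V,\qquad \mu_+\phi_+-\mu_-\phi_-=H-bx_d\quad\text{on }\Gamma_t .
\end{gathered}\tag{1.1}
$$

Here $\nabla\phi_\pm$ are the fluid velocities, $\nu$ is the outer normal, $V$ is the normal velocity, and $H$ is the trace of the second fundamental form $\mathrm{II}$, with $H=n$ on $S$. The viscosities satisfy $\mu_\pm\ge0$ and $\mu_++\mu_-=1$, and $b\in\mathbb R$. In the notation of [10], $\mu_\pm=(1\pm A_\mu)/2$ and $b=A_{\rho\sigma}$.

A *solution* on a time interval is a smooth family of smooth bubbles satisfying (1.1). Set

$$
U=\frac{nb}{\mu_++n\mu_-},\qquad \lambda_*=\frac{2d(d+1)}{2\mu_++d\mu_-}.
$$

The translating balls $B_1(x+Ute_d)$ are solutions. Constants $c,C$ depend only on $d$ and $\mu_\pm$ unless a subscript indicates otherwise. In particular they do not depend on $b$.

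### 1.2 Previous results

Smooth near-circular bubbles were studied in [6, 16]. Gancedo, García-Juárez, Patel and Strain proved stability for $d=2$ and all $\mu_\pm,b$. They first treated subcritical perturbations of explicit size [9], and then radial graphs that are small in the critical Wiener space $\mathcal F^{1,1}\subset C^1$ [10].

The strongest result on bubbles that I know is due to Gancedo, García-Juárez, Haziot, Patel and Strain [8]. It treats $d=3$, equal viscosities, and radial graphs that are small in $W^{1,\infty}$. In the main theorems of [8, 10], the smallness of the critical norm depends on $b$, and the exponential rate is not identified.

For unbounded graphs with $d=2$ and equal viscosities, Chen, Hu and Nguyen [4] treat Lipschitz data under a smallness condition in $\dot B^1_{\infty,\infty}$ that depends on the Lipschitz norm; see also [13]. With a viscosity jump, they prove local well-posedness in every dimension for gradients with a logarithmic modulus of continuity [5]. They note that their method does not appear to close in the Lipschitz class.

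### 1.3 New results

Let $s_\Omega$ be the signed distance to $\Gamma$, negative in $\Omega$, and put

$$\mathbf d(\Omega,\Omega')=\|s_\Omega-s_{\Omega'}\|_{L^\infty(\mathbb R^d)}.$$

This dominates the Hausdorff distance between the boundaries.

A bubble is **$(\delta,r_0)$-flat** if for every $x\in\Gamma$ and $0<r\le r_0$ there is a unit vector $e$ with

$$|s_\Omega(y)-e\cdot(y-x)|\le\delta r\qquad\text{for all }y\in B_r(x).$$

Up to a factor 2 in $\delta$ and $r_0$, this is the two-sided Reifenberg condition: $\Gamma\cap B_r(x)$ lies within $\delta r$ of a hyperplane through $x$, and the two remaining parts of the ball lie in different phases.

**Theorem A (well-posedness).** There are constants $0<\delta_0<\delta_1$ and $c,C$, depending only on $d,\mu_\pm$ and satisfying $C\delta_0\le\delta_1$, with the following property. Let $\Omega_0$ be $(\delta,r_0)$-flat with $0<\delta\le\delta_0$. Let $R_0\ge\max(r_0,\operatorname{diam}\Omega_0)$ and

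$$T^{1/3}=c\,\delta\min\{r_0(r_0/R_0)^{4d},\ (|b|R_0)^{-1}\}.\tag{1.2}$$

1. There is a solution on $(0,T]$, real analytic in space and time, such that $\Omega_t$ is $(C\delta,r_0/2)$-flat and
$$|\Omega_t|=|\Omega_0|,\qquad \mathbf d(\Omega_t,\Omega_0)\le C\delta t^{1/3},\qquad |\nabla^k\mathrm{II}|\le C_kt^{-(k+1)/3}\quad(k\ge0).$$
2. It is unique among solutions that converge to $\Omega_0$ in $\mathbf d$ as $t\to0$ and are $(\delta_1,r_1)$-flat for some $r_1>0$ and all small $t$.
3. If $\Omega_0'$ satisfies the same hypotheses and $\varepsilon=\mathbf d(\Omega_0,\Omega_0')$, then $\mathbf d(\Omega_t,\Omega'_t)\le C'(\varepsilon+\varepsilon^{1/2}t^{1/6})$, with $C'=C'(d,\mu_\pm)$.

**Theorem B (global stability).** There is $C$ with the following property. Let $\Omega_0$ be $(\delta_0,r_0)$-flat, with $r_0\le1$ and $|\Omega_0|=|B_1|$. Put $K=r_0^{-1}e^{1+\sqrt{|b|}}$ and suppose that

$$B_{1-\varepsilon}\subset\Omega_0\subset B_{1+\varepsilon},\qquad \varepsilon\le K^{-C}.$$

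Then the solution exists and is analytic for all $t>0$. For some $x_\infty\in\mathbb R^d$,

$$\mathbf d\big(\Omega_t,B_1(x_\infty+Ute_d)\big)\le\varepsilon^{1/5}e^{-\lambda_*t}\qquad(t\ge0),$$

and $\Gamma_t-x_\infty-Ute_d\to S$ in every $C^k$. For every $b$, the rate $\lambda_*$ cannot be increased.

**Theorem C (sharpness of the threshold).** Let $\mu_+>0$ and let $|b|$ be sufficiently large. There is an analytic radial graph $\Gamma_0=\{(1+f_0(\omega))\omega:\omega\in S\}$ with $|\Omega_0|=|B_1|$, whose solution exists up to a time $t_*\le C/|b|$, such that

$$\|f_0\|_{C^4}\le e^{-c\sqrt{|b|}},\qquad \inf_x\mathbf d(\Omega_{t_*},B_1(x))\ge|b|^{-C}.$$

Consequently Theorem B fails if $\sqrt{|b|}$ is replaced by $o(\sqrt{|b|})$ in the definition of $K$.

When $\mu_+=0$, a moving frame removes gravity, so $b$ plays no role. For radial graphs, Theorem B has the following consequence.

**Corollary D.** There are $c,C$ such that Theorem B applies to every radial graph with $|\Omega_0|=|B_1|$,

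$$\|f_0\|_{B^1_{\infty,\infty}(S)}\le c\qquad\text{and}\qquad\|f_0\|_{L^\infty}\le e^{-C(1+\sqrt{|b|})}.$$

Since $\mathcal F^{1,1}\subsetneq W^{1,\infty}\subsetneq B^1_{\infty,\infty}$, these results improve the stability theorems of [8, 10] in four ways.

- No bound on the slope is needed. Corollary D allows nowhere differentiable graphs. Theorem B also allows slowly winding spirals, and small-angle von Koch curves of Hausdorff dimension greater than one.
- All dimensions and viscosities are covered. The Lipschitz case with $d=3$ and $\mu_+\neq\mu_-$ is already outside [8].
- The scale-invariant smallness is independent of $b$. Only the amplitude depends on $b$, and the order of its logarithm is optimal.
- The decay rate is optimal. It equals $6$ when $d=2$.

The constants $\delta_0,c,C$ are not computed. Theorem C concerns transient growth and does not exclude later convergence. I do not reprove the linearly growing radius of analyticity in [10]; for $d=2$ that result applies once our solution has become small in $C^2$.

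### 1.4 Method

We write $\Gamma_t$ as a normal graph over a mollification of $\Gamma_0$ at scale $t^{1/3}$. Comparison with smoothings at every scale was used by Hershkovits [11] for mean curvature flow of Reifenberg sets. Our equation is nonlocal and of third order, and it has no maximum principle. The main step is a decay estimate for the transmission problem across a multiscale interface (Proposition 3.2), which lets us localize the equation.

The compactness argument behind that estimate follows the approach of Byun and Wang [3]. The time-weighted contraction is in the spirit of Koch and Lamm [12], and analyticity comes from Angenent's parameter trick [1]. The linearization at the ball was analysed for $d=2,3$ in [8, 9, 10, 14]. An exponentially small threshold of the kind in Theorem C was predicted for Saffman–Taylor fingers by Bensimon [2].

## 2. Reference surfaces

Fix $\alpha=\frac12$. For a function $u$ on a hypersurface, $\|u\|_{\sigma,r}$ denotes its $C^\sigma$ norm after the hypersurface is dilated by $1/r$, taken as a supremum over graph charts of unit size. We write $\|u\|_\sigma=\|u\|_{\sigma,1}$.

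The rescaling $x\mapsto x/r$, $t\mapsto t/r^3$ preserves (1.1) and replaces $b$ by $br^2$. We will use the following immediate consequence of the definition of $\mathbf d$, where $d_H$ is the Hausdorff distance:

$$d_H(\Gamma,\Gamma')\le\epsilon\ \text{ and }\ \Omega\triangle\Omega'\subset\{|s_\Omega|\le\epsilon\}\quad\Longrightarrow\quad\mathbf d(\Omega,\Omega')\le3\epsilon.\tag{2.1}$$

In Sections 2–5, $\Omega_0$ is $(\delta,r_0)$-flat with $\delta\le\delta_1$, and $T$ is given by (1.2). We take $0<t\le2T$ and write $r=t^{1/3}$. Let $\varphi\ge0$ be a radial mollifier supported in $B_1$, and define

$$\rho(t,\cdot)=\varphi_r*s_{\Omega_0},\qquad O_t=\{\rho(t,\cdot)<0\},\qquad\Sigma_t=\{\rho(t,\cdot)=0\}.$$

**Lemma 2.1.** For small $\delta$, the sets $O_t$ form a smooth family of bubbles with boundaries $\Sigma_t$, and $\mathbf d(O_t,\Omega_0)\le C\delta r$.

Moreover, let $J\ge20$, $\delta\le\delta(J)$ and $x_0\in\Sigma_{t_0}$. After a suitable rigid motion taking $x_0$ to $0$, and after rescaling $t_0$ to $1$ with $\rho$ treated as a length,

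$$\|\rho-x_d\|_{C^k([1/J,1]\times B_J)}\le C_{J,k}\,\delta\qquad(k\ge0).\tag{2.2}$$

*Proof.* Rescale $t_0$ to $1$. By (1.2), the rescaled $r_0$ is at least $1/\delta\ge J+2$. Since $|\rho(1,\cdot)-s_{\Omega_0}|\le1$, both $\Sigma_1$ and $O_1\triangle\Omega_0$ lie within distance $1$ of $\Gamma_0$.

For $x\in\Gamma_0$, flatness gives $|s_{\Omega_0}(y)-e\cdot(y-x)|\le(J+2)\delta$ on $B_{J+2}(x)$. Convolution with $\varphi_r$ preserves affine functions. Hence $\rho-e\cdot(y-x)$ is $O(\delta)$ in every $C^k([1/J,1]\times B_{J+1}(x))$. Choosing $x$ with $|x-x_0|\le1$ and using $\rho(1,x_0)=0$ gives (2.2).

In particular, $\Sigma_1\cap B_{10}(x)$ is a single graph within $C\delta$ of the approximating plane. The distance bound now follows from (2.1). Distinct components of $\Sigma_1$ would be at distance at least $1$ from each other. This is impossible, since $\Gamma_0$ is connected and $d_H(\Sigma_1,\Gamma_0)\le C\delta$. ∎

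Call a bubble **$\eta$-smooth at scale $r$** if the following holds at each $x\in\Gamma$. After a rigid motion taking $x$ to $0$ and a dilation by $1/r$, the bubble agrees in $B_1$ with the subgraph of a function of $C^{3+\alpha}$ norm at most $\eta$.

**Lemma 2.2.** Let $\delta\le\eta\le c$.

(a) If $\|h\|_{3+\alpha,r}\le\eta r$ on $\Sigma_t$, then the normal graph $\{x+h(x)\nu(x)\}$ bounds a bubble that is $C\eta$-smooth at all scales up to $2r$. Two such bubbles are at distance at most $3\|h-h'\|_\infty$.

(b) If $\Omega$ is $\eta$-smooth at scale $r$ and $\mathbf d(\Omega,O_t)\le\eta r$, then $\Gamma$ is a normal graph over $\Sigma_t$ with $\|h\|_{3+\alpha,r}\le C\eta r$.

(c) Under the hypotheses of (b), $\Omega$ is $(C\eta,r_0/2)$-flat.

*Proof.* Rescale to $r=1$. By (2.2), normal coordinates around $\Sigma_t$ are locally $C\delta$-close in $C^5$ to Euclidean coordinates. Together with (2.1), this gives (a).

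For (b), let $x\in\Gamma$. On $B_{1/4}(x)$, each of $s_\Omega$ and $s_{O_t}$ is within $C\eta$ of the signed distance to a tangent plane of its own boundary. The two functions differ by at most $\eta$, so the oriented planes differ by at most $C\eta$. Thus near $x$ both surfaces are single graphs over the same plane, with $C^{3+\alpha}$ norms at most $C\eta$. The implicit function theorem in normal coordinates gives $h$ locally. Every point of either surface is within $\eta$ of the other, so these local functions define $h$ on all of $\Sigma_t$, with graph $\Gamma$.

For (c), use the graph representation at radii $R\le1/4$. For $1/4\le R\le r_0/2$, choose $x_0\in\Gamma_0$ within $C\eta$ of $x$. Then use the flatness of $\Omega_0$ in $B_{2R}(x_0)$ and the bound $\mathbf d(\Omega,\Omega_0)\le C\eta$. ∎

Call a smooth bubble $O$ with boundary $\Sigma$ **$\eta$-admissible** if it has these two properties:

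- In each ball $B_{10}(x)$ with $x\in\Sigma$, it is a rotated subgraph, centred at $x$, with $C^8$ norm at most $\eta$.
- For some $R_1\ge1/\eta$, it is $(\eta,R_1)$-flat and $\operatorname{diam}O\le R_1^{1+1/(4d)}$.

Rescale $t_0$ to $1$ and take $R_1=r_0/(2t_0^{1/3})$, computed in the original variables. The rescaled diameters are at most $4(R_0/r_0)R_1$. If $c$ in (1.2) is small, then $R_1\ge\delta^{-1}(4R_0/r_0)^{4d}$. Lemmas 2.1 and 2.2(c) therefore show that

$$\text{the rescaled bubbles }O_t,\ 1/J\le t\le1,\text{ are }C_J\delta\text{-admissible, with }R_1\ge1/\delta.\tag{2.3}$$

## 3. The transmission problem

Let $O$ be a bubble with $C^{1+\alpha}$ boundary $\Sigma$. Let $W$ be the union of those phases $O^\pm$ for which $\mu_\pm>0$, and put $a=1/\mu_\pm$ there. Let $\mathcal H$ be the space of $\psi\in H^1_{\rm loc}(\mathbb R^d)$ with $\nabla\psi\in L^2$ and $\psi=0$ a.e. outside $W$.

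Given $g$ on $\Sigma$ and a vector field $F$, we seek $p$, with $\nabla p\in L^2$ in each phase and $p=0$ a.e. outside $W$, such that

$$p_--p_+=g\ \text{ on }\Sigma,\qquad\int_Wa(\nabla p+F)\cdot\nabla\psi=0\quad\text{for all }\psi\in\mathcal H.\tag{3.1}$$

After an extension of $g$ is subtracted, the Lax–Milgram theorem gives a solution, and $\nabla p$ is unique. For $F=0$, define $G_\Sigma g=a\,\partial_\nu p$, with the trace taken from $W$. Then $G_\Sigma1=0$ and $\int_\Sigma G_\Sigma g=0$. Setting $p_\pm=-\mu_\pm\phi_\pm$ turns (1.1) into

$$V=-G_\Gamma(H-bx_d).\tag{3.2}$$

In an inviscid phase, $\phi$ is recovered from its Neumann data $V$.

Gradients and Hölder norms in the bulk are taken separately in each phase. We write $\langle F\rangle_B=(|B|^{-1}\int_B|F|^2)^{1/2}$.

We use the classical local Schauder estimate; see [7] for the two-phase case. If $\Sigma\cap B_4$ is a graph through $0$ of small $C^2$ norm, and (3.1) holds in $B_4$ with $g=0$, then

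$$\|\nabla p\|_{C^\alpha(B_3)}\le C\big(\langle\nabla p\rangle_{B_4}+\|F\|_{C^\alpha(B_4)}\big).\tag{3.3}$$

Call $q\in H^1(B)$ **$a$-harmonic** in a ball $B$ if $q$ vanishes a.e. outside $W$ and $\int_Wa\nabla q\cdot\nabla\psi=0$ for all $\psi\in\mathcal H\cap H_0^1(B)$.

**Lemma 3.1.** There is $C_0$ such that, for every $\theta\in(0,\frac14)$, there is $\eta(\theta)>0$ with the following property. If $O^\pm\supset B_1\cap\{\pm x_d>\eta(\theta)\}$ and $q$ is $a$-harmonic in $B_1$, then

$$\langle\nabla q\rangle_{B_\theta}\le C_0\langle\nabla q\rangle_{B_1}.$$

*Proof.* Consider any sequence of such configurations with slab widths tending to zero and $\langle\nabla q_k\rangle_{B_1}=1$. If both phases are viscous, subtract the mean of $q_k$. Otherwise $q_k$ vanishes on a fixed open set. In both cases Poincaré's inequality gives a subsequence converging to some $q$, weakly in $H^1$ and strongly in $L^2$.

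The limit is $a$-harmonic for the flat interface. With two viscous phases, this holds because the coefficients converge boundedly a.e. With one, $q$ is harmonic in one half-ball and zero in the other.

By (3.3), $|\nabla q|\le C$ in $B_{1/2}$. In the one-phase case $q(0)=0$, so in both cases Caccioppoli's inequality applies to $q_k-q(0)$. It gives

$$\limsup_k\langle\nabla q_k\rangle_{B_\theta}\le C\theta^{-1}\langle q-q(0)\rangle_{B_{2\theta}}\le C_1,$$

with $C_1$ independent of $\theta$. The lemma follows by contradiction, with $C_0=C_1+1$. ∎

For the rest of this section, $O$ is $\eta_0$-admissible, where $\eta_0=\eta_0(d,\mu_\pm)$ is small. Put $N=\{\operatorname{dist}(\cdot,\Sigma)<1\}$.

**Proposition 3.2.** Suppose that $F$ is supported in $\overline N$ and $\|F\|_{C^\alpha}+\|g\|_{1+\alpha}\le1$. Then the solution of (3.1) satisfies

$$\|\nabla p\|_{C^\alpha(N)}\le C,\qquad\langle\nabla p\rangle_{B_R(x)}\le CR^{-1/4}\quad(x\in\Sigma,\ 1\le R\le R_1).$$

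*Proof.* We first estimate the volume of $N$. Let $\vartheta\in[\eta_0,1)$ and $R\le R_1$. By flatness, $\Sigma\cap B_R(x)$ is covered by $C\vartheta^{-n}$ balls of radius $\vartheta R$ centred on $\Sigma$. Fix $\vartheta$ with $C\vartheta^{-n}\le\vartheta^{-n-1/4}$ and iterate down to unit scale. This gives the first bound in

$$|N\cap B_R(x)|\le CR^{d-3/4}\quad(1\le R\le R_1),\qquad|N|\le CR_1^{d-1/2}.\tag{3.4}$$

The second bound follows because, by the diameter condition, $N$ is covered by $CR_1^{1/4}$ balls of radius $R_1$ centred on $\Sigma$.

Subtract a $C^{1+\alpha}$ extension of the jump, supported in $N$ on one viscous side. By (3.4), this extension satisfies the asserted bounds. So we may assume $g=0$, and then $p\in\mathcal H$.

Put $E(R)=R^{1/4}\langle\nabla p\rangle_{B_R(x)}$. Testing (3.1) with $p$ gives $\|\nabla p\|_{L^2}^2\le C|N|$, so $E(R_1)\le C$.

For $1\le R\le R_1$, let $q$ be $a$-harmonic in $B_R(x)$ with $p-q\in\mathcal H\cap H^1_0(B_R(x))$. Testing with $p-q$ gives

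$$\langle\nabla(p-q)\rangle_{B_R(x)}\le C\langle F\rangle_{B_R(x)}\le CR^{-1/4}.$$

Fix $\theta$ with $C_0\theta^{1/4}\le\frac12$, and take $\eta_0\le\eta(\theta)$. Lemma 3.1 applied to $q$ yields

$$E(\theta R)\le\tfrac12E(R)+C.$$

Iteration gives $E\le C$ on $[1,R_1]$. The Hölder bound then follows from (3.3). ∎

For small $h\in C^{1+\alpha}(\Sigma)$, let $G[h]$ be the operator $G$ of the normal graph of $h$, pulled back to $\Sigma$.

**Lemma 3.3.** The map $h\mapsto G[h]\in\mathcal L(C^{1+\alpha},C^\alpha)$ extends holomorphically to the complex ball $\|h\|_{1+\alpha}<c$, and it is bounded there by $C$.

*Proof.* Choose $\zeta\in C_c^\infty(-1,1)$ equal to $1$ near $0$. Define

$$\Theta_h(y+s\nu(y))=y+(s+\zeta(s)h(y))\nu(y)$$

on $N$, and let $\Theta_h$ be the identity elsewhere. Put $A_h=(\det D\Theta_h)D\Theta_h^{-1}D\Theta_h^{-T}$. The pulled-back pressure $\tilde p$ solves (3.1) with $F=(A_h-I)\nabla\tilde p$. The matrix $A_h-I$ is supported in $N$, is holomorphic in $h$, and has $C^\alpha$ norm at most $C\|h\|_{1+\alpha}$.

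Write the solution operator of Proposition 3.2 as $\nabla p|_N=\mathcal Sg+\mathcal TF$. Then

$$\nabla\tilde p|_N=\sum_{k\ge0}\big(\mathcal T(A_h-I)\big)^k\mathcal Sg,$$

and the series converges in $C^\alpha$. Finally, $G[h]g=a\,\nu_h\cdot D\Theta_h^{-T}\nabla\tilde p$, where the unit normal $\nu_h$ of the graph is a holomorphic function of $(h,\nabla h)$ near zero. ∎

Let $\Lambda=(-\Delta)^{1/2}$ on $\mathbb R^n$. Fix $\chi\in C_c^\infty(B_2^n)$ equal to $1$ on $B_1^n$, and put $\chi_R=\chi(\cdot/R)$.

**Lemma 3.4 (localization).** Let $2\le R\le R_1/10$. Let $Z:B^n_{10R}\to\Sigma$ satisfy $\|Z-(y,0)\|_{C^4}\le\epsilon\le c$. Suppose that $\Psi(y,y_d)=Z(y)+y_de_d$ maps $B_{10R}\cap\{\pm y_d>0\}$ into $O^\pm$. Then

$$\big\|\chi_R\,(G_\Sigma\Delta_\Sigma u)\circ Z+\Lambda^3(\chi_R\,u\circ Z)\big\|_{C^\alpha(\mathbb R^n)}\le(CR^{-1/4}+C_R\epsilon)\|u\|_{3+\alpha}.$$

*Proof.* Normalize $\|u\|_{3+\alpha}=1$. Let $g=\Delta_\Sigma u$, let $p$ solve (3.1) with $F=0$, and put $\tilde g=\chi_{4R}\,g\circ Z$. The flat problem with jump $\tilde g$ has the solution

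$$p^0_\pm=\mp\mu_\pm e^{-|y_d|\Lambda}\tilde g.$$

It satisfies $|\nabla p^0|\le C/(1+|y_d|)$, and $a\,\partial_dp^0=\Lambda\tilde g$ on $\{y_d=0\}$.

In $B_{4R}$, the function $q=p\circ\Psi-p^0$ solves the flat problem with zero jump and source

$$F=\big((\det D\Psi)D\Psi^{-1}D\Psi^{-T}-I\big)\nabla(p\circ\Psi).$$

Proposition 3.2 and interior estimates for harmonic functions give $\|F\|_{C^\alpha(B_{4R})}\le C_R\epsilon$ and $\langle\nabla q\rangle_{B_{4R}}\le CR^{-1/4}$. Applying (3.3) at scale $R$, we obtain

$$\|(G_\Sigma g)\circ Z-\Lambda\tilde g\|_{C^\alpha(B^n_{3R})}\le CR^{-1/4}+C_R\epsilon.\tag{3.5}$$

Next, write $\delta_kv=v(\cdot+k)-v$. The singular integral formula for $\Lambda$ gives

$$\Lambda(\chi_R\tilde g)-\chi_R\Lambda\tilde g=\tilde g\Lambda\chi_R-c_n\int\frac{\delta_k\chi_R\,\delta_k\tilde g}{|k|^{n+1}}\,dk.$$

We have $\|\delta_k\chi_R\|_\alpha\le C\min(1,|k|/R)$ and $\|\delta_k\tilde g\|_\alpha\le C\min(1,|k|)$. Hence this commutator has $C^\alpha$ norm at most $CR^{-1}\log R$.

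Finally, the product rule gives

$$\|\chi_R\tilde g-\Delta(\chi_R\,u\circ Z)\|_{1+\alpha}\le C(R^{-1}+\epsilon).$$

Since $\Lambda:C^{1+\alpha}\to C^\alpha$ is bounded and $\Lambda\Delta=-\Lambda^3$, these two estimates and (3.5) prove the lemma. ∎

## 4. The linear evolution

The surfaces $\Sigma_t$ move with normal velocity $w=-\partial_t\rho/|\nabla\rho|$. We identify them with one manifold by the flow of $-\partial_t\rho\,\nabla\rho/|\nabla\rho|^2$, and $\partial_t$ now denotes differentiation along this flow. Write $G_t$ and $\Delta_t$ for the operators on $\Sigma_t$.

For $T'\le2T$ and $\gamma\in\{\frac12,1\}$, let $\mathcal X_\gamma$ and $\mathcal Y_\gamma$ be the Banach spaces of continuous functions of $(t,x)$, $0<t\le T'$, with finite norms

$$\|u\|_{\mathcal X_\gamma}=\sup_tr^{-\gamma}\|u(t)\|_{3+\alpha,r},\qquad\|f\|_{\mathcal Y_\gamma}=\sup_tr^{3-\gamma}\|f(t)\|_{\alpha,r}.$$

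**Proposition 4.1.** For small $\delta$ and every $f\in\mathcal Y_\gamma$, the equation $\partial_tu=G_t\Delta_tu+f$ has a unique solution $u\in\mathcal X_\gamma$. It satisfies

$$\|u\|_{\mathcal X_\gamma}\le C\|f\|_{\mathcal Y_\gamma}.\tag{4.1}$$

*Proof.* The semigroup $e^{-t\Lambda^3}$ is uniformly bounded on $L^\infty(\mathbb R^n)$. On the Littlewood–Paley block of frequency $2^j$, its norm is at most $Ce^{-ct8^j}$. By Duhamel's formula, a compactly supported solution of $\partial_tv+\Lambda^3v=F$ on $[\tau,1]$, with $0<\tau\le\frac12$, therefore satisfies

$$\|v(1)\|_{3+\alpha}\le C\Big(\|v(\tau)\|_\infty+\int_\tau^1\|F\|_\infty\,dt+\sup_{[1/2,1]}\|F\|_\alpha\Big).\tag{4.2}$$

The constant is independent of $\tau$.

Let $u\in\mathcal X_\gamma$ be a solution, and put $A=\|u\|_{\mathcal X_\gamma}$. Fix $t_0$ and $x_0\in\Sigma_{t_0}$. Pass to the coordinates of (2.2) with $J=\max(30R,1/\tau)$, where $\tau$ and $R$ are chosen below. Multiply $u$ by $t_0^{-\gamma/3}$ and $f$ by $t_0^{1-\gamma/3}$. The equation and both norms are then unchanged.

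Let $Z_1:B^n_{10R}\to\Sigma_1$ be the graph parametrization, and let $Z_t$ be its transport by the flow. By (2.2) and (2.3), Lemma 3.4 applies to $Z_t$ for $\tau\le t\le1$, with $\epsilon=C_J\delta$, once $\delta$ is small in terms of $J$. Thus $v=\chi_R\,u\circ Z_t$ satisfies

$$\partial_tv+\Lambda^3v=\chi_R\,f\circ Z_t+\mathcal E,\qquad\|\mathcal E\|_\alpha\le C_\tau(R^{-1/4}+C_J\delta)A.$$

We have $\|v(\tau)\|_\infty\le C\tau^{1/6}A$ and $\int_0^1t^{\gamma/3-1}dt\le6$. Apply (4.2) and take the supremum over $(t_0,x_0)$. This gives

$$A\le C\|f\|_{\mathcal Y_\gamma}+\big(C\tau^{1/6}+C_\tau R^{-1/4}+C_{\tau,R}\,\delta\big)A.$$

Choose first $\tau$, then $R$, and then $\delta$, so that the bracket is at most $\frac12$. This proves (4.1), and hence uniqueness.

For existence we use two standard facts [15].

- The interior and exterior Dirichlet-to-Neumann operators $\Lambda_\mp$ of a smooth closed hypersurface are classical pseudodifferential operators with principal symbol $|\xi|$, and they depend smoothly on the hypersurface.
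- On a closed manifold, let $A(t)$ be a smooth family of classical operators of positive order with positive principal symbol. Then the Cauchy problem for $\partial_t+A(t)$ is solvable in $C^\infty$, by Gårding's inequality.

Modulo constants, $G_t=(\mu_-\Lambda_-^{-1}+\mu_+\Lambda_+^{-1})^{-1}$. So $-G_t\Delta_t$ has principal symbol $|\xi|^3$. Hence every smooth $f$ vanishing near $t=0$ has a smooth solution vanishing near $t=0$.

By cutting off and mollifying, any $f\in\mathcal Y_\gamma$ is a locally uniform limit of such functions that are bounded in $\mathcal Y_\gamma$. The corresponding solutions are bounded in $\mathcal X_\gamma$ by (4.1), and their time derivatives are locally bounded. A subsequence converges in $C^{3+\alpha/2}$, locally uniformly in time, to a solution in $\mathcal X_\gamma$. ∎

**Remark 4.2.** The proof of (4.1) allows $f$ to have a jump in time, and it uses only (2.2) and (2.3). These also hold for the constant family $\Sigma_t=S$, with $\rho=|x|-1$, on a sufficiently short fixed time interval. So (4.1) holds for that family. The same is true of Lemma 2.2(b).

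## 5. Proof of Theorem A

Put $\eta=\sqrt{\delta_1}$. All constants that enter smallness conditions on $\delta_1$ below are independent of $\delta_1$.

**Step 1: existence.** To obtain analyticity later, we solve the more general equation

$$V=-\kappa\,G_\Gamma(H-bx_d)+\xi\cdot\nu\tag{5.1}$$

on $(0,T']$. The parameters satisfy $\delta':=\delta+|\kappa-1|+T'^{2/3}|\xi|<2\delta_1$.

Let $\Gamma_t$ be the normal graph of $h(t)$ over $\Sigma_t$, with normal $\nu_h$ and curvature $H_h$. Since $\partial_t\nu=-\nabla w$, its normal velocity is $((w+\partial_th)\nu-h\nabla w)\cdot\nu_h$. So (5.1) reads $\partial_th=G_t\Delta_th+\mathcal R_t(h)$, where

$$\mathcal R_t(h)=-w+\frac{(h\nabla w+\xi)\cdot\nu_h-\kappa\,G_t[h]\big(H_h-b(x_d+h\nu_d)\big)}{\nu\cdot\nu_h}-G_t\Delta_th.$$

Rescale $t$ to $1$. By (2.2), $w$ and the second fundamental form of $\Sigma_t$ are $O(\delta)$ in every $C^k$. The quantities $\nu_h$ and $H_h$ are holomorphic functions of $(h,\nabla h,\nabla^2h)$ near zero. For complex $h$ with $\|h\|_{3+\alpha}<c$ we have:

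- $H_h=-\Delta_th+O(\delta+\|h\|_{3+\alpha}^2)$ in $C^{1+\alpha}$;
- $\nu\cdot\nu_h=1+O(\|h\|_{3+\alpha}^2)$ in $C^\alpha$;
- $G_t[h]=G_t+O(\|h\|_{3+\alpha})$ in $\mathcal L(C^{1+\alpha},C^\alpha)$, by Lemma 3.3.

The operator $G_t[h]$ annihilates constants. After a constant is subtracted from $x_d$, the rescaled gravity term has $C^{1+\alpha}$ norm at most $C|b|r^2(R_0/r)$, which is at most $C\delta$ by (1.2). Hence $\mathcal R_t$ is holomorphic in $(h,\kappa,\xi)$, and

$$\|\mathcal R_t(h)\|_\alpha\le C(\delta'+\|h\|^2_{3+\alpha}).$$

By Cauchy's estimate on the ball of radius $2\eta$, the Lipschitz constant of $\mathcal R_t$ on the ball of radius $\eta$ is at most $C\eta$. In the original variables, for $\|h\|_{3+\alpha,r},\|h'\|_{3+\alpha,r}\le\eta r$, this says

$$r^2\|\mathcal R_t(0)\|_{\alpha,r}\le C\delta',\qquad r^3\|\mathcal R_t(h)-\mathcal R_t(h')\|_{\alpha,r}\le C\eta\|h-h'\|_{3+\alpha,r}.\tag{5.2}$$

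If $\|h\|_{\mathcal X_1}\le\eta$, then $\mathcal R_t(h(t))$ is continuous in $(t,x)$. Indeed, $h$ is continuous in time with values in $C^3$, by interpolation. The pressures, pulled back to a fixed domain, are therefore continuous in the energy norm. They are locally bounded in $C^{1+\alpha}$ near the interface, so they are continuous in $C^1$ there.

By (5.2) and Proposition 4.1, the map $h\mapsto(\partial_t-G_t\Delta_t)^{-1}\mathcal R(h)$ is a contraction of the closed ball of radius $\eta$ in $\mathcal X_1$, provided $\delta_1$ is small. Its fixed point $h_{\kappa,\xi}$ has norm at most $C\delta'$. It is real for real parameters. It is holomorphic in $(\kappa,\xi)$, being a uniform limit of holomorphic Picard iterates.

Take $T'=2T$ and $h=h_{1,0}$. The resulting bubbles $\Omega_t$ satisfy (3.2). By Lemmas 2.1 and 2.2, they are $C\delta$-smooth at all scales up to $2r$, they are $(C\delta,r_0/2)$-flat, and $\mathbf d(\Omega_t,\Omega_0)\le C\delta r$.

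Their volume is constant because $\int V=0$. It equals $|\Omega_0|$, because the covering argument for (3.4) shows that $\Gamma_0$ has Lebesgue measure zero.

**Step 2: analyticity.** Fix $t_0\le T$, take $T'=t_0$, and rescale $t_0$ to $1$. For real parameters with $|\kappa-1|+|\xi|<\delta_1$, the family $\Omega_{\kappa t}+t\xi$ solves (5.1). It is $C\delta_1$-smooth at scale $r$ and lies within $C\delta_1r$ of $O_t$. By Lemma 2.2(b), its height function has $\mathcal X_1$ norm at most $C\delta_1\le\eta$. That height function is therefore $h_{\kappa,\xi}$.

Consequently, for every $x\in\Sigma_1$,

$$x-\xi+h_{\kappa,\xi}(1,x)\,\nu(x)\in\Gamma_\kappa .$$

Fix $x$ and let $\xi$ range over $\nu(x)^\perp$. Near the point $(1,x+h(1,x)\nu(x))$, this represents the space-time interface as the graph of $(\kappa,\xi)\mapsto h_{\kappa,\xi}(1,x)$. This function is holomorphic and bounded on a complex ball of fixed radius. Hence the interface is analytic, and Cauchy's estimates give the bounds on $\nabla^k\mathrm{II}$. This proves part 1, for all $\delta\le\delta_1$.

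**Step 3: comparison.** Let $\eta_1=c\eta$ with $c$ small. Suppose that $\Omega'_t$ is a solution on $(0,T']$, $T'\le T$, such that

$$\Omega_t'\text{ is }\eta_1\text{-smooth at scale }r,\qquad\mathbf d(\Omega'_t,\Omega_0)\le\eta_1r+\varepsilon.\tag{5.3}$$

We claim that

$$\mathbf d(\Omega_t,\Omega_t')\le C'\big(\varepsilon+(\varepsilon r)^{1/2}\big).\tag{5.4}$$

It suffices to treat $\varepsilon>0$. Put $r_\varepsilon=\varepsilon/\eta_1$. For $t\le2r_\varepsilon^3$, the triangle inequality gives (5.4).

For $t\ge r_\varepsilon^3$, Lemma 2.2(b) represents $\Gamma'_t$ by a height function $h'$ with $\|h'\|_{3+\alpha,r}\le\eta r$. Let $\zeta$ be smooth, equal to $0$ on $[0,1]$ and to $1$ on $[2,\infty)$. Set $u=\zeta(t/r_\varepsilon^3)(h-h')$. Then

$$\partial_tu-G_t\Delta_tu=\zeta\,\big(\mathcal R_t(h)-\mathcal R_t(h')\big)+r_\varepsilon^{-3}\zeta'\,(h-h').$$

By (4.1) with $\gamma=\frac12$, and by (5.2),

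$$\|u\|_{\mathcal X_{1/2}}\le C\eta\|u\|_{\mathcal X_{1/2}}+Cr_\varepsilon^{1/2}.$$

Absorbing the first term and using Lemma 2.2(a) proves (5.4).

If $\delta_1$ is small, the solution constructed from any $(\delta_1,r_1)$-flat bubble $\Omega_0'$ satisfies (5.3) with $\varepsilon=\mathbf d(\Omega_0,\Omega'_0)$. This proves part 3.

**Step 4: uniqueness.** A smooth bubble is $(\delta_1,r_1)$-flat for some $r_1>0$. A solution that is smooth up to its initial time satisfies (5.3) with $\varepsilon=0$ for a short time, because it has bounded velocity and bounded geometry. It therefore agrees with the constructed solution for a short time. Restarting at the last time of agreement shows that two solutions which agree at one time agree afterwards.

Now let $\Omega_t'$ be as in part 2. For small $s>0$, the family $\Omega'_{s+t}$ is the solution constructed from $\Omega_s'$, on a time interval independent of $s$. So it satisfies (5.3) with $\varepsilon=\mathbf d(\Omega_s',\Omega_0)$. Letting $s\to0$ in (5.4) gives $\Omega'_t=\Omega_t$ for small $t$, and hence on the whole common interval.

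Taking $\delta_0=\delta_1/C$ completes the proof. ∎

## 6. Dynamics near the ball

### 6.1 The reduced equation

Let $\Pi_\ell$ be the projection onto spherical harmonics of degree $\ell$. Write $f_\ell=\Pi_\ell f$ for $\ell\ge1$, and $z=\omega_d$. Consider a solution of volume $|B_1|$ of the form

$$\Gamma_t=\{x(t)+(1+f(t,\omega))\omega:\omega\in S\}.$$

With $\mathbf n_f=\omega-\nabla f/(1+f)$, equation (3.2) becomes

$$
\begin{gathered}
\partial_tf=\mathcal N(f)-(\dot x-Ue_d)\cdot\mathbf n_f,\\
\mathcal N(f)=-|\mathbf n_f|\,G[f]\big(H_f-b(1+f)z\big)-Ue_d\cdot\mathbf n_f.
\end{gathered}\tag{6.1}
$$

The derivative of $f$ with respect to the centre is $-\mathbf n_f$, which is close to $-\omega$ when $f$ is small in $C^1$. By the inverse function theorem, there is then a unique nearby centre for which $\Pi_1f=0$. The required shift is $O(\|f\|_\infty)$ and is smooth in time. We always use this centre.

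As in [10], the volume constraint gives $|\Pi_0f|\le C\|f\|_\infty^2$. So $f$ and $v=\Pi_{\ge2}f$ have comparable Hölder norms.

Write $\mathcal N=\mathcal N_0+b\mathcal N_1$, with $\mathcal N_0,\mathcal N_1$ independent of $b$. Apply Lemma 3.3 to a fixed dilate of $S$. It shows that $\mathcal N_0:C^{3+\alpha}\to C^\alpha$ and $\mathcal N_1:C^{1+\alpha}\to C^\alpha$ are analytic near $0$. Also $D\mathcal N_0(0)=G_S(\Delta_S+n)$, and $\mathcal N(0)=0$, as verified in the proof of Lemma 6.1.

Put $P=2+|b|$ and $\mathcal L=\Pi_{\ge2}D\mathcal N(0)$. Apply $\Pi_1$ and then $\Pi_{\ge2}$ to (6.1). For small $\|v\|_{3+\alpha}$ we obtain

$$
\begin{gathered}
|\dot x-Ue_d|\le CP\|v\|_{3+\alpha},\qquad\partial_tv=\mathcal Lv+Q,\\
\|Q\|_\alpha\le CP\|v\|_{3+\alpha}^2,\qquad\|\mathcal Lv-G_S\Delta_Sv\|_\alpha\le CP\|v\|_{1+\alpha}.
\end{gathered}\tag{6.2}
$$

While $\|v\|_{3+\alpha}$ stays below a small constant, the bubbles are $(\delta_0,c)$-flat. Theorem A then continues the solution analytically for a uniform time. So a priori bounds on $\|v\|_{3+\alpha}$ suffice for continuation.

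### 6.2 Linear estimates

**Lemma 6.1.** Put $\beta=Ud/n$ and $m_\ell=\big(\frac{\mu_+}{\ell+n-1}+\frac{\mu_-}\ell\big)^{-1}$. For $\ell\ge2$,

$$(\mathcal Lv)_\ell=-a_\ell v_\ell+b_\ell\,\Pi_\ell(zv_{\ell+1}),$$

where

$$a_\ell=m_\ell(\ell-1)(\ell+n),\qquad b_\ell=\mu_+\beta\,m_\ell\,\frac{2\ell+n-1}{\ell+n-1}.$$

In particular $a_2=\lambda_*$.

*Proof.* In the frame moving with velocity $Ue_d$, use the potentials $\psi_\pm=\phi_\pm-Ux_d$. Since $b+U(\mu_+-\mu_-)=\mu_+\beta$, the jump condition becomes

$$\mu_+\psi_+-\mu_-\psi_-=H-\mu_+\beta x_d.$$

For the ball, up to constants, the potentials are

$$\psi_-^0=0,\qquad\psi_+^0=-Ux_d\Big(1+\frac1{n|x|^d}\Big).$$

On $S$ they satisfy $\partial_\nu\psi^0_\pm=0$ and $\psi_+^0=-\beta z$. This verifies that the ball translates with speed $U$.

Let $\psi^1_\pm$ be the first variations in a smooth direction $f$, and let $g=D\mathcal N(0)f$. Harmonicity gives $\partial_\nu^2\psi_+^0=-\Delta_S\psi^0_+$ on $S$. The linearized boundary conditions are therefore

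$$
\begin{gathered}
g=\partial_\nu\psi^1_-=\partial_\nu\psi^1_++\beta\operatorname{div}_S(f\nabla z),\\
\mu_+\psi_+^1-\mu_-\psi_-^1=-(\Delta_S+n)f-\mu_+\beta zf.
\end{gathered}
$$

On degree $\ell$, the normal derivative is multiplication by $\ell$ inside and by $-(\ell+n-1)$ outside. Eliminating $\psi^1_\pm$ gives

$$\frac{g_\ell}{m_\ell}=-(\ell-1)(\ell+n)f_\ell+\mu_+\beta\,\Pi_\ell\Big(zf+\frac{\operatorname{div}_S(f\nabla z)}{\ell+n-1}\Big).$$

Multiplication by $z$ changes the degree by exactly one. Moreover,

$$2\operatorname{div}_S(f\nabla z)=\Delta_S(zf)-z\Delta_Sf-nzf.$$

Inserting the eigenvalues $-\ell(\ell+n-1)$ of $\Delta_S$, we find

$$\Pi_\ell\operatorname{div}_S(f\nabla z)=-(\ell+n-1)\,\Pi_\ell(zf_{\ell-1})+\ell\,\Pi_\ell(zf_{\ell+1}).$$

The terms containing $f_{\ell-1}$ cancel, and the formula follows. ∎

For $d=2$ this is the triangular system of [10], with coupling factor $2\mu_+=1+A_\mu$. The arXiv version of [10] prints $1-A_\mu$, which does not affect its theorem. The coupling must vanish at $\mu_+=0$, where gravity only translates the bubble.

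**Lemma 6.2.** On $\Pi_{\ge2}L^2(S)$ we have $\|e^{t\mathcal L}\|\le e^{C(1+\sqrt{|b|})}e^{-\lambda_*t}$.

*Proof.* Finite sums of spherical harmonics are invariant and dense, so it suffices to consider them. We have $|b_\ell|\le C|b|\ell$. Also $a_\ell-a_2\ge2c_0\ell^3$ for $\ell\ge3$, with some $c_0>0$.

Let $X=C_1\sqrt{|b|}$, and define weights by $w_3=1$ and $w_{\ell+1}=w_\ell\max(1,X^2/\ell^2)$. If $C_1$ is large, then

$$|b_\ell|\frac{w_\ell}{w_{\ell+1}}\le c_0\ell^3,\qquad1\le w_\ell\le\sup_{j\ge0}\Big(\frac{X^j}{j!}\Big)^2\le e^{2X}.$$

Let $\partial_tv=\mathcal Lv$, and put $y_\ell=w_\ell\|v_\ell\|_{L^2}$. Since $|z|\le1$,

$$\frac12\frac d{dt}\sum_{\ell\ge3}y_\ell^2\le\sum_{\ell\ge3}\big(-a_\ell y_\ell^2+c_0\ell^3y_\ell y_{\ell+1}\big)\le-(a_2+c_0)\sum_{\ell\ge3}y_\ell^2.$$

Thus $\|\Pi_{\ge3}v(t)\|_{L^2}\le e^{2X}e^{-(a_2+c_0)t}\|v(0)\|_{L^2}$. Integrating $\partial_tv_2=-a_2v_2+b_2\Pi_2(zv_3)$ finishes the proof. ∎

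Smooth solutions of (6.2) satisfy Duhamel's formula for this semigroup. To see this, project onto degrees at most $\ell$. The additional forcing $b_\ell\Pi_\ell(zv_{\ell+1})$ tends to zero as $\ell\to\infty$.

**Lemma 6.3.** There is $N_0=N_0(d,\mu_\pm)$ with the following property. Let $|\lambda|\le\lambda_*+P^2$, and let $v$ be as in (6.2), with $\|v\|_{3+\alpha}\le P^{-N_0}$ on $[0,t_1]$. Then

$$\sup_{[0,t_1]}e^{\lambda t}\|v\|_{3+\alpha}\le P^{N_0}\Big(\|v(0)\|_{3+\alpha}+\sup_{[0,t_1]}e^{\lambda t}\|v\|_{L^2}\Big).$$

*Proof.* Let $\tau=cP^{-2}$, so that $|\lambda|\tau\le1$. Extend $v$ by $v(0)$ to negative times. With $\zeta$ as in Step 3 of Section 5, apply Remark 4.2 to $u(s)=\zeta(3s/\tau)\,v(t-\tau+s)$ on $(0,\tau]$. This gives

$$\|v(t)\|_{3+\alpha}\le\sup_{s\in[t-\tau,t]}P^C\big(\|\partial_sv-G_S\Delta_Sv\|_\alpha+\|v\|_\alpha\big).$$

For $s<0$, the expression under the supremum is at most $P^C\|v(0)\|_{3+\alpha}$.

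For $s>0$, use (6.2) and the interpolation inequality

$$\|v\|_{1+\alpha}\le\epsilon\|v\|_{3+\alpha}+C\epsilon^{-C}\|v\|_{L^2},$$

with $\epsilon$ a suitable negative power of $P$. If $N_0$ is large, the expression is at most $\frac16\|v\|_{3+\alpha}+P^C\|v\|_{L^2}$, with $C$ independent of $N_0$.

Multiply by $e^{\lambda t}$ and take the supremum over $t$. Since $e/6<\frac12$, the first term can be absorbed. ∎

We take $N_0$ large enough that $P^{-N_0}$ is below the smallness constants of Section 6.1.

We also need a lower bound on the distance to balls. If $f$ is small and $\Pi_1f=0$, then

$$\inf_y\mathbf d(\Omega,B_1(y))\ge c\|f\|_\infty\ge c'\|v\|_{L^2}.\tag{6.3}$$

To prove it, place the centre at $0$ and let $m=\mathbf d(\Omega,B_1(y))$. We may assume $m\le\|f\|_\infty$. Then $|y|\le2\|f\|_\infty$. Evaluating the signed distances on $\Gamma$ gives $|f-y\cdot\omega|\le m+C\|f\|_\infty^2$. Applying $I-\Pi_1$ yields (6.3).

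### 6.3 Proof of Theorem B

The unit ball is $(\delta_0,\delta_0)$-flat. Apply Theorem A to $\Omega_0$ and to $B_1$, with flatness parameters $(\delta_0,\min(r_0,\delta_0))$ and with $R_0=4$. Then $K^{-C}\le T\le1$. Since $\mathbf d(\Omega_0,B_1)\le\varepsilon$, part 3 gives

$$\mathbf d(\Omega_t,B_1(Ute_d))\le C\varepsilon^{1/2}\qquad(0\le t\le T).\tag{6.4}$$

The bubble $\Omega_T$ is $C\delta_0$-smooth at scale $T^{1/3}$. By Remark 4.2, $\Gamma_T$ is therefore a radial graph of small slope, and $\|f(T)\|_\infty\le C\varepsilon^{1/2}$. Both properties persist after recentring. The curvature bounds of Theorem A give $\|f(T)\|_{C^8}\le K^C$. By interpolation,

$$\|v(T)\|_{3+\alpha}\le K^C\varepsilon^{1/4}.$$

Let $M(t)=\sup_{T\le s\le t}e^{\lambda_*(s-T)}\|v(s)\|_{3+\alpha}$. Duhamel's formula, Lemma 6.2 and (6.2) give

$$e^{\lambda_*(t-T)}\|v(t)\|_{L^2}\le K^C\Big(\|v(T)\|_{L^2}+M(t)^2\int_0^\infty e^{-\lambda_*s}ds\Big).$$

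As long as $M\le P^{-N_0}$, Lemma 6.3 then yields

$$M(t)\le K^C\big(\|v(T)\|_{3+\alpha}+M(t)^2\big).\tag{6.5}$$

Suppose $\varepsilon$ is below a sufficiently large negative power of $K$. A continuity argument gives $M\le K^C\varepsilon^{1/4}$ throughout, so the solution is global.

By (6.2), $x(t)-Ute_d$ converges to some $x_\infty$ with $|x_\infty|\le K^C\varepsilon^{1/4}$, and the error is at most $K^C\varepsilon^{1/4}e^{-\lambda_*t}$. Together with (6.4), this bounds the distance in Theorem B by $K^C\varepsilon^{1/4}e^{-\lambda_*t}$. After enlarging the exponent in the hypothesis, this is at most $\varepsilon^{1/5}e^{-\lambda_*t}$.

Restarting Theorem A at each time bounds $f$ uniformly in every $C^k$ for large $t$. Convergence in $C^k$ follows by interpolation.

For optimality of the rate, let $Y$ be a nonzero spherical harmonic of degree two. Start from $f=\epsilon Y+\text{const}$, with the constant fixed by the volume. For small $\epsilon$, the argument for (6.5), run from time $0$, gives $M\le C_b\epsilon$. Since $\mathcal LY=-\lambda_*Y$, Duhamel's formula gives

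$$\|v(t)-\epsilon e^{-\lambda_*t}Y\|_{L^2}\le C_b\epsilon^2e^{-\lambda_*t}.$$

By (6.3), the distance from $\Omega_t$ to every unit ball is at least $c\epsilon e^{-\lambda_*t}$ for all $t$. ∎

### 6.4 Proof of Corollary D

Let $m=\|f_0\|_{B^1_{\infty,\infty}}$, and work in local coordinates $y$ on $S$. For $r\approx2^{-j}$, the Littlewood–Paley truncation $S_jf_0$ satisfies

$$\|f_0-S_jf_0\|_\infty\le Cmr,\qquad\|\nabla^2S_jf_0\|_\infty\le Cm/r.$$

So on each ball of radius comparable to $r$, the function $f_0$ is within $Cmr$ of an affine function.

In the coordinates $(y,|x|)$, the interface therefore lies locally in a slab of width $Cmr$ that separates the phases. This holds whatever the slope of the affine function. On balls of radius $Cr$, polar coordinates differ by $O(r^2)$ from a uniformly invertible affine map.

Hence $\Omega_0$ is $(C(m+r_0),r_0)$-flat for small $r_0$. Take $m$ and $r_0$ to be small multiples of $\delta_0$, and apply Theorem B. ∎

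### 6.5 Proof of Theorem C

By reflection we may assume $b>0$. We use data invariant under the orthogonal maps fixing $e_d$. By uniqueness, the solution and the remainder $Q$ have the same symmetry.

Let $Y_\ell$ be the $L^2$-normalized zonal harmonics, positive at $e_d$. The Gegenbauer recurrence gives, for $\ell\ge1$,

$$\int_SzY_\ell Y_{\ell+1}=\Big(\frac{(\ell+1)(\ell+n-1)}{(2\ell+n-1)(2\ell+n+1)}\Big)^{1/2}=\frac12+O(\ell^{-1}).$$

For $v=\sum_{\ell\ge2}y_\ell Y_\ell$, the equation $\partial_tv=\mathcal Lv$ thus reads

$$\dot y_\ell=-a_\ell y_\ell+k_\ell y_{\ell+1},\qquad a_\ell=\ell^3+O(\ell^2),\qquad0<k_\ell=\mu_+\beta\,(\ell+O(1)).$$

Put $L=\lfloor\sqrt{\mu_+\beta/3}\rfloor$, which is comparable to $\sqrt b$, and $\lambda=\frac32L^3$. For large $b$ we have $\lambda\le P^2$.

**Upper bound for linear growth.** With $k_1=0$,

$$\sup_{\ell\ge2}\big(-a_\ell+\tfrac12(k_\ell+k_{\ell-1})\big)=2L^3+O(L^2).$$

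For large $b$, the energy identity therefore gives

$$\|e^{t\mathcal L}\|\le e^{5\lambda t/3}\quad\text{on zonal functions in }\Pi_{\ge2}L^2.\tag{6.6}$$

**Lower bound for linear growth.** Let $j=\lfloor L/20\rfloor$. For large $b$ and $L-j\le\ell\le L$, we have $a_\ell\le1.05L^3$ and $k_\ell\ge k:=2.8L^3$. The coefficients of $e^{t\mathcal L}Y_L$ are nonnegative, and repeated integration gives

$$y_{L-j}(t)\ge e^{-1.05L^3t}\,\frac{(kt)^j}{j!}.$$

Take $t_1=j/k\le C/b$ and use $j!\le e\sqrt j\,(j/e)^j$. Then

$$A:=\max_{0\le t\le t_1}e^{-\lambda t}\|e^{t\mathcal L}Y_L\|_{L^2}\ge\frac{e^{j/12}}{e\sqrt j}\ge e^{c\sqrt b}.$$

Let $t_*$ be a time at which the maximum is attained.

**The nonlinear solution.** Put $\theta=P^{-2N_0-2}$ and $\epsilon=\theta e^{-\lambda t_*}/A$. Take $f_0=\epsilon Y_L+\text{const}$, with the constant fixed by the volume. Since $\|Y_L\|_{C^4}\le CL^C$, we have $\|f_0\|_{C^4}\le e^{-c\sqrt b}$ for large $b$.

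For $t\le t_*$ define

$$M(t)=\sup_{s\le t}e^{\lambda(t_*-s)}\|v(s)\|_{3+\alpha}.$$

Then $M(0)\le\theta$. By the choice of $t_*$,

$$e^{\lambda(t_*-t)}\,\epsilon\|e^{t\mathcal L}Y_L\|_{L^2}\le\theta,\qquad\text{with equality at }t=t_*.$$

As long as $M\le P^{-N_0}$, (6.2) and (6.6) give

$$
\begin{aligned}
\|v(t)-\epsilon e^{t\mathcal L}Y_L\|_{L^2}&\le CPM(t)^2\int_0^te^{5\lambda(t-s)/3}e^{-2\lambda(t_*-s)}ds\\
&\le CPM(t)^2e^{-2\lambda(t_*-t)}.
\end{aligned}\tag{6.7}
$$

Lemma 6.3 with exponent $-\lambda$ now yields

$$M\le P^{N_0}(2\theta+CPM^2).$$

If $M\le3P^{N_0}\theta$, then $CPM^2\le9C\theta/P\le\theta/2$ for large $b$, and so $M\le\frac52P^{N_0}\theta$. By continuity, the solution exists on $[0,t_*]$ and satisfies $M\le3P^{N_0}\theta<P^{-N_0}$ there.

Finally, (6.7) gives $\|v(t_*)\|_{L^2}\ge\theta/2$. By (6.3),

$$\inf_x\mathbf d(\Omega_{t_*},B_1(x))\ge c\theta\ge b^{-C}.\qquad∎$$
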